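\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}

\title[Critical exponents via splitting]{Critical exponents for some nonlinear stochastic heat equations via an order-preserving splitting scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the transition from extinction to survival for one-dimensional stochastic heat equations with a saturating drift and multiplicative space-time white noise. These equations define the multiplicative noise universality class of Grinstein, Mu\~noz and Tu. We prove that, at distance $\eps\ge0$ from the critical point, every moment of the solution equals $\min(t,\eps^{-3/2})^{-\theta+o(1)}$, where $\theta\in(2/3,4/3]$ depends neither on the order of the moment nor on the saturation. We also identify the near-critical scaling limit of the logarithm of the solution. The proofs use a Lie--Trotter splitting scheme with large time steps.
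\end{abstract}

\maketitle
{\small\noindent{\bf AMS Classification.} 60H15. 60K35. 82C27. 60H35.

\medskip\noindent{\bf Keywords.} Stochastic heat equation. Splitting scheme. Absorbing phase transition. Critical exponents. Directed landscape.}

\section{Introduction}

The scaling theory proposed by Grinstein, Mu\~noz and Tu in 1996--97 \cite{GMT,TGM} made heat equations with saturation and multiplicative noise a basic model of a phase transition out of equilibrium. The same critical behaviour is expected in nonequilibrium wetting \cite{HLMP,MH} and in the synchronization of extended chaotic systems \cite{AP}. See \cite{Mu} for a survey.

This work proves the scaling laws of that theory in dimension one. We consider
\begin{equation}\label{eq:spde}
\left\lbrace
\begin{aligned}
&\partial_tu=\tfrac12\partial_{xx}^2u+\bigl(\tfrac1{24}+\eps\bigr)u-uV(u)+u\dot W,\qquad t>0,\ x\in\R,\\
&u(0,x)=1,
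\end{aligned}
\right.
\end{equation}
where $\dot W$ is a space-time white noise and the product is in the It\^o sense. The standard examples are $V(u)=u$ and $V(u)=u^2$. The constant $1/24$ compensates the exponential decay caused by the noise \cite{ACQ}. Formally, $\log u$ is a Kardar--Parisi--Zhang (KPZ) interface below a wall. This observation and simulations led to the following predictions \cite{GMT,TGM,MH,Mu}.
\begin{enumerate}
\item At $\eps=0$ the mean density decays like $t^{-\theta}$. For small $\eps>0$ it settles at the order $\eps^\beta$, with $\beta>1$.
\item These exponents are the same for all moments and all saturation terms.
\item The relevant time and length scales are $\eps^{-3/2}$ and $\eps^{-1}$, and $\beta=3\theta/2$.
\item At $\eps=0$, the mean mass produced by a localized initial value behaves like $t^{2/3-\theta}$.
\end{enumerate}

The closest rigorous works that we know of concern the existence of phases. On a circle, Khoshnevisan, Kim, Mueller and Shiu \cite{KKMS} obtain nontrivial invariant measures for weak noise and extinction for strong noise. For branching random walks in a space-time random environment, survival is decided by the sign of a polymer free energy \cite{CY}, and the critical process dies out \cite{GM}. These works do not give critical exponents, and we know of no earlier proof of (1)--(4). The \emph{linear} equation is understood much better: its logarithm converges to the directed landscape \cite{DOV,Wu}. That limit theorem does not by itself control the moments of \eqref{eq:spde}. At $\eps=0$ the typical size of $-\log u$ is $t^{1/3}$, so the moments come from rare events which involve every scale.

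Our method shares the idea of splitting with the work of Br\'ehier, Cohen and Ulander \cite{BCU} on positivity-preserving integrators. They write the nonlinearity as $u$ times a factor and freeze this factor during a time step. They then compose exactly solvable flows which preserve positivity, and read off a property of the equation from the scheme. We use a splitting in another regime: the time step $\tau$ tends to infinity, and errors are measured on $\log u$. The scheme is
\begin{equation}\label{eq:scheme}
u^{\rm LT}_{j+1}=\min\bigl\{1,\ e^{\eps\tau}L_{j\tau,(j+1)\tau}u^{\rm LT}_j\bigr\},
\end{equation}
where $L$ is the exact flow of the linear equation. Since both substeps preserve order, their errors do not add up. After $n$ steps the error on $\log u$ is of order at most $\tau^{1/3}\log^2n$, whereas $\log u$ is of order $(n\tau)^{1/3}$.

We obtain the following results.
\begin{itemize}
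\item There is a universal $\theta\in(2/3,4/3]$ such that $\E[u(t,x)^m]=\min(t,\eps^{-3/2})^{-\theta+o(1)}$ for all $m>0$, see Theorem~\ref{theo:main}. Hence $\beta=3\theta/2\in(1,2]$, see Corollary~\ref{cor:beta}.
\item In the near-critical window, $\log u$ converges under the KPZ scaling to an explicit functional of the directed landscape, see Theorem~\ref{theo:limit}.
\item The relation (4) holds, see Theorem~\ref{theo:local}.
\end{itemize}
We characterize $\theta$ as a survival exponent for paths in the directed landscape. We do not compute its value, and the power laws are proved up to the stated $o(1)$ in the exponent.

Three further ideas are borrowed. Deducing exponents from a scaling limit, one scale at a time, is classical in planar percolation \cite{Ke,LSW}. Estimating a persistence probability through the increments of an expected maximum is in the spirit of \cite{Mo}. Lemma~\ref{lem:depth} uses Lindley's recursion \cite{Li}.

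Section~\ref{sec:setting} gives the assumptions and the results we quote. Section~\ref{sec:scheme} describes the scheme and states the theorems, which are compared with published simulations in Section~\ref{sec:num}. The proofs are in Section~\ref{sec:proofs}. Section~\ref{sec:local} treats localized initial values, and Appendix~\ref{sec:app} proves three auxiliary inequalities.

\section{Setting}\label{sec:setting}

Let $(\mathcal F_t)_{t\ge0}$ be the filtration of the noise. The letters $c,C$ stand for positive constants whose values may change. Throughout, $\eps\in[0,1]$.

\subsection{Description of the SPDE}

\begin{assumption}\label{ass:V}
The function $V\colon[0,\infty)\to[0,\infty)$ is nondecreasing and unbounded, and $z\mapsto zV(z)$ is locally Lipschitz continuous. For some $\alpha\in(0,1]$ one has $V(z)\le C(z^\alpha+z^{1/\alpha})$.
\end{assumption}

This assumption is in force from now on. If $V$ is replaced by $V(\cdot\wedge K)$, the drift is globally Lipschitz continuous. There is then a unique mild solution. It is nonnegative and it increases with the initial value and with the drift \cite{Sh}. These solutions decrease as $K\to\infty$ and are dominated by the solution of the linear equation. Their limit $u$ is therefore a mild solution of \eqref{eq:spde}, with a continuous version. This is the usual construction for dissipative drifts, and $u$ always denotes this solution. The law of $u(t,\cdot)$ is invariant under translations.

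\subsection{The linear equation and its scaling limit}

Let $Z(s,y;t,x)$, $s<t$, be the fundamental solution of $\partial_tZ=\frac12\partial_{xx}^2Z+\frac1{24}Z+Z\dot W$. Set
\[
L_{s,t}w(x)=\int_\R Z(s,y;t,x)w(y)\,{\rm d}y,\qquad a_\tau=(\tau/2)^{1/3},\qquad b_\tau=(2\tau^2)^{1/3},
\]
and $S^\tau(x,y)=a_\tau^{-1}\log Z(0,b_\tau y;\tau,b_\tau x)$. Note that $b_\tau^2/(2\tau)=a_\tau$. We use the following known facts.

\begin{enumerate}
\item[(F1)] The field $Z$ is continuous and positive, satisfies the Chapman--Kolmogorov identity, and is independent over disjoint time intervals. The law of the field $S^\tau(x,y)+(x-y)^2$ is invariant under translations of $\R^2$ and under the exchange of $x$ and $y$. For $x\le x'$ and $y\le y'$,
\[
S^\tau(x,y)+S^\tau(x',y')\ge S^\tau(x,y')+S^\tau(x',y).
\]
See \cite{AKQ,AJRS}.
\item[(F2)] Uniformly in $\tau\ge1$, one has $\PP(\sup_{0\le x\le1}|S^\tau(x,0)|\ge r)\le Ce^{-cr^{3/2}}$. This combines the one-point tail bounds of \cite{CG1,CG2} with \cite[Theorem 1.3]{CGH}.
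\item[(F3)] As $N\to\infty$, the field $a_N^{-1}\log Z(Ns,b_Ny;Nt,b_Nx)$ converges in law, uniformly on compact subsets of $\{s<t\}$, to the directed landscape $\cL(y,s;x,t)$ \cite{Wu}.
\item[(F4)] The landscape is continuous and independent over disjoint time intervals. For $r<s<t$ it satisfies
\[
\cL(x,r;z,t)=\max_y\,[\cL(x,r;y,s)+\cL(y,s;z,t)].
\]
Its law is invariant under translations, time reversal, and the scalings $\cL\mapsto q^{-1}\cL(q^2x,q^3s;q^2y,q^3t)$. The variable $\cL(0,0;0,1)$ has the GUE Tracy--Widom law, whose support is $\R$. See \cite{DOV}. The field $S^\infty(x,y)=\cL(x,0;y,1)$ is called the Airy sheet.
\item[(F5)] The process $x\mapsto\sup_z\cL(x,0;z,1)$ is a rescaled Airy$_1$ process. Its marginal has support $\R$, and it is ergodic \cite{Pu}. If $B$ is an independent two-sided Brownian motion of variance $2$, then $x\mapsto\sup_y[B(y)+\cL(y,0;x,t)]$ has the same increments in law as $B$. See \cite{MQR,NQR}.
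\end{enumerate}
Fact (F5) is needed only for the strict inequality $\theta>2/3$.

\section{The order-preserving splitting scheme}\label{sec:scheme}

\subsection{Description of the scheme}

We split \eqref{eq:spde} into two subsystems:
\begin{itemize}
\item the linear stochastic equation, whose flow over $[s,s+\tau]$ is $e^{\eps\tau}L_{s,s+\tau}$;
\item the ordinary differential equation $z'=-zV(z)$ at each point of space.
\end{itemize}
For $V(z)=z$ the second flow is $z\mapsto z/(1+\tau z)$. It agrees with $z\mapsto\min(z,1)$ up to a factor polynomial in $\tau$, which is invisible at the logarithmic scale $a_\tau$. This leads to \eqref{eq:scheme}.

Take $\tau=N\delta$ and $\eps=\mu a_N/N$, with $\mu\ge0$ and $N$ large. At the logarithmic scale, integrals become suprema. In view of (F3), we therefore define the \emph{limit scheme} by $h_0=0$ and
\begin{equation}\label{eq:limitscheme}
h_{j+1}(x)=\min\Bigl\{0,\ \mu\delta+\sup_y\bigl[h_j(y)+\cL(y,j\delta;x,(j+1)\delta)\bigr]\Bigr\}.
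\end{equation}
For $\delta=t/n$ we write $\mathcal H^{\mu,n}(t,x)=h_n(x)$.

It is convenient to number the steps backwards from the final time. A \emph{path} is a vector $\bx=(x_0,\dots,x_n)\in\R^{n+1}$, and $|\bx|=\sum_i|x_i|$. Given functions $S_1,\dots,S_n$ on $\R^2$, the \emph{sums} of the path are
\[
\sigma_0=0,\qquad \sigma_j=\sum_{i=1}^jS_i(x_{i-1},x_i).
\]

\begin{proposition}\label{propo:path}
Let $S_i(x,y)=\delta^{-1/3}\cL(\delta^{2/3}y,t-i\delta;\delta^{2/3}x,t-(i-1)\delta)$. These are independent Airy sheets, and
\begin{equation}\label{eq:path}
\mathcal H^{\mu,n}(t,x)=\delta^{1/3}\sup_{\bx\colon x_0=\delta^{-2/3}x}\ \min_{0\le j\le n}\bigl(\sigma_j+j\mu\delta^{2/3}\bigr).
\end{equation}
Moreover, $\mathcal H^{\mu,2n}\le\mathcal H^{\mu,n}$.
\end{proposition}

\begin{proof}
The map $z\mapsto\min(z,0)$ is continuous and preserves order, so it commutes with suprema. Iterating \eqref{eq:limitscheme} gives \eqref{eq:path}. Deleting every second point of a path removes terms from the minimum. By the composition rule in (F4), it does not decrease the remaining terms.
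\end{proof}

We can thus define $\mathcal H^\mu=\lim_{k\to\infty}\mathcal H^{\mu,2^k}$. For independent Airy sheets $S_1,S_2,\dots$, we also set
\begin{equation}\label{eq:qn}
H_n(x)=\sup_{\bx\colon x_0=x}\ \min_{0\le j\le n}\sigma_j,\qquad
q_n=\PP\Bigl(\sup_{|x|\le\log^2n}H_n(x)\ge-\log^2n\Bigr).
\end{equation}
In words, $q_n$ is the probability that some path starting near the origin makes $n$ steps without a significant loss. It does not involve $V$.

\subsection{Scaling results}

\begin{theorem}\label{theo:main}
The limit $\theta=-\lim_{n\to\infty}\log q_n/\log n$ exists and satisfies $2/3<\theta\le4/3$. Let $V$ satisfy Assumption~\ref{ass:V} and let $m>0$. For $t>0$ and $\eps\in[0,1]$, set $T=\min(t,\eps^{-3/2})$. Then
\begin{equation}\label{eq:main}
\E[u(t,x)^m]=T^{-\theta+o(1)}\qquad\text{as }T\to\infty,
\end{equation}
uniformly in $t$, $\eps$ and $x$.
\end{theorem}

Taking $\eps=0$, or letting $t\to\infty$ first, gives the two classical exponents.

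\begin{corollary}\label{cor:beta}
Let $m>0$. For $\eps=0$ one has $\E[u(t,x)^m]=t^{-\theta+o(1)}$. As $\eps\downarrow0$, the lower and upper limits of $\E[u(t,x)^m]$ as $t\to\infty$ are both $\eps^{\beta+o(1)}$, where $\beta=3\theta/2\in(1,2]$.
\end{corollary}

The next result describes typical values.

\begin{theorem}\label{theo:limit}
Let $V$ satisfy Assumption~\ref{ass:V}, let $\mu\ge0$ and take $\eps=\mu a_N/N$. As $N\to\infty$,
\[
a_N^{-1}\log u(Nt,b_Nx)\longrightarrow\mathcal H^\mu(t,x)
\]
in the sense of finite-dimensional distributions on $(0,\infty)\times\R$. For each $(t,x)$ one has $-\infty<\mathcal H^\mu(t,x)<0$ almost surely.
\end{theorem}

For $\mu>0$, the scales of time, space and $\log u$ in this theorem are $\eps^{-3/2}$, $\eps^{-1}$ and $\eps^{-1/2}$. In the notation of the physics literature, $\nu_\parallel=3/2$, $\nu_\perp=1$ and $z=3/2$.

\section{Comparison with numerical experiments}\label{sec:num}

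We report no new simulation. The experiments in \cite{TGM} give $\theta\approx1.1$ and $\beta\approx1.7$. Those in \cite{KKKGH}, for a lattice model believed to be in the same class, give $\theta\approx1.18$. These values lie within our bounds and are consistent with $\beta=3\theta/2$.

Without noise, and with $V(z)=z^\alpha$, the density decays like $t^{-1/\alpha}$ at the critical point. The independence of $\theta$ from $V$ and $m$ is thus an effect of the noise.

\section{Proofs of the main results}\label{sec:proofs}

We first compare $u$ with the limit scheme, and then study the limit scheme by itself. Section~\ref{sec:moments} combines the two to prove Theorem~\ref{theo:main}, except for the strict inequality, which is proved in Section~\ref{sec:strict}.

\subsection{Auxiliary inequalities}

The next three inequalities are proved in Appendix~\ref{sec:app}.
\begin{itemize}
\item For every $m>0$,
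\begin{equation}\label{eq:moment}
\sup_{\eps\in[0,1]}\ \sup_{t\ge0}\ \E\Bigl[\sup_{0\le x\le1}u(t,x)^m\Bigr]<\infty.
\end{equation}
\item For $\tau\in[1,\infty]$, let the \emph{envelope constant} of $S^\tau$ be the least $M\ge0$ for which the first inequality below holds on $\R^2$. Uniformly in $\tau$,
\begin{equation}\label{eq:env}
|S^\tau(x,y)+(x-y)^2|\le M+\log(2+|x|+|y|),\qquad \PP(M>r)\le Ce^{-r}.
\end{equation}
\item Uniformly in $\tau\ge2$,
\begin{equation}\label{eq:max}
\PP\Bigl(\sup_{0<s\le\tau}\|L_{0,s}\one_{[-2b_\tau,2b_\tau]}\|_\infty>e^{ra_\tau}\Bigr)\le Ce^{-cr}.
\end{equation}
\end{itemize}

Apart from \eqref{eq:moment}, the nonlinearity enters through the following lemma, in which the factor $V(u)$ is frozen. The lemma holds for any bounded, continuous, nonnegative initial value.

\begin{lemma}\label{lem:freeze}
Let $s<t$. Almost surely,
\begin{equation}\label{eq:up}
u(t,\cdot)\le e^{\eps(t-s)}L_{s,t}u(s,\cdot).
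\end{equation}
Let $\eps'\in[0,\eps]$ and $\gamma>0$. Almost surely, the following holds for all $w=\lambda\one_{[z,z+1]}$ with $\lambda>0$ and $z\in\Z$. If $u(s,\cdot)\ge w$ and $e^{\eps'(r-s)}\|L_{s,r}w\|_\infty\le\gamma$ for all $r\in(s,t]$, then
\begin{equation}\label{eq:low}
u(t,\cdot)\ge e^{(\eps'-V(\gamma))(t-s)}L_{s,t}w.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat $V(\cdot\wedge K)$ with $K\ge\gamma$, and rational $\lambda$. Inequality \eqref{eq:up} follows from the comparison principle and $V\ge0$.

Let $v$ and $\tilde v$ start from $w$ at time $s$, with parameter $\eps'$ and with saturations $V(\cdot\wedge K)$ and $V(\cdot\wedge\gamma)$. Both are at most $e^{\eps'(r-s)}L_{s,r}w$. Until this function first exceeds $\gamma$ they solve the same equation, and so they coincide. Finally, $u\ge v$ on $\{u(s,\cdot)\ge w\}$, and $\tilde v$ dominates the solution with the constant factor $V(\gamma)$.
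\end{proof}

\subsection{Convergence analysis}

Fix $n$, and let $t\ge n\tau$. In this subsection $a=a_\tau$ and $b=b_\tau$. Let $\sigma_j^\tau$ denote the sums of a path for the sheets
\[
S_i^\tau(x,y)=a^{-1}\log Z\bigl(t-i\tau,by;t-(i-1)\tau,bx\bigr),\qquad 1\le i\le n.
\]
By (F3), these sheets converge in law to independent Airy sheets as $\tau\to\infty$. If $M_i$ are their envelope constants, every path satisfies
\begin{equation}\label{eq:tight}
\sigma_n^\tau-x_0^2/4\le M_1+\dots+M_n+C_n-c_n|\bx|^2.
\end{equation}

\begin{lemma}\label{lem:upper}
There are numbers $\kappa_\tau$, depending on $n$ and tending to $0$ as $\tau\to\infty$, with the following property. Suppose that $u(t-i\tau,y)\le e^{\sqrt a}(1+|y|)$ for $0\le i\le n$ and $y\in\R$. Then every $x_0\in\R$ is the first point of a path such that
\[
a^{-1}\log u(t,bx_0)\le\min_{0\le j\le n}\bigl(\sigma^\tau_j+j\eps\tau/a\bigr)+\kappa_\tau(1+|\bx|).
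\]
\end{lemma}

\begin{proof}
Put $g_i(x)=a^{-1}\log u(t-i\tau,bx)$ and $\kappa=Ca^{-1/2}$. The hypothesis gives $g_i(x)\le\kappa(1+|x|)$. By \eqref{eq:up},
\[
e^{ag_{i-1}(x)}\le 2b\,e^{\eps\tau}\int_\R e^{a[S_i^\tau(x,y)+g_i(y)]+|y|}\ \tfrac12e^{-|y|}\,{\rm d}y.
\]
The integral is an average. Hence, given $x_{i-1}$, there is $x_i$ with
\[
g_{i-1}(x_{i-1})\le\eps\tau/a+S_i^\tau(x_{i-1},x_i)+g_i(x_i)+\kappa(1+|x_i|).
\]
Add these inequalities for $i\le j$ and bound $g_j(x_j)$. The claim follows with $\kappa_\tau=(n+2)\kappa$.
\end{proof}

For the converse, let $I(x)=[\lfloor bx\rfloor,\lfloor bx\rfloor+1]$. Given $0\le\mu'\le\min(1,\eps\tau/a)$, define
\[
\underline\sigma_j=\sum_{i=1}^j\Bigl(\inf\bigl\{S_i^\tau(x,y)\colon bx\in I(x_{i-1}),\ by\in I(x_i)\bigr\}+\mu'-\frac1a\Bigr).
\]
Since $b\to\infty$ and the sheets are tight, $\underline\sigma_j-\sigma^\tau_j-j\mu'\to0$ in probability, uniformly over paths in a bounded set.

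\begin{lemma}\label{lem:lower}
Let $A\ge1$ and $r\ge2$, and let $\tau$ be large. There is an event of probability at least $1-CnAe^{-cr}$, determined by the noise in $[t-n\tau,t]$, on which the following holds. Let $\bx$ be a path in $[-A,A]$ and let $\ell\le\min_j\underline\sigma_j-2r$. If $u(t-n\tau,\cdot)\ge e^{a(\ell-\underline\sigma_n)}$ on $I(x_n)$, then $u(t,\cdot)\ge e^{a\ell}$ on $I(x_0)$.
\end{lemma}

\begin{proof}
Take the event that $\|L_{t-i\tau,t-i\tau+s}\one_{I(x)}\|_\infty\le e^{ra}$ for all $1\le i\le n$, $s\le\tau$ and $|x|\le A$. Its probability is bounded by \eqref{eq:max} and a union bound.

We show by downward induction that $u(t-j\tau,\cdot)\ge e^{a(\ell-\underline\sigma_j)}$ on $I(x_j)$. Since $\ell-\underline\sigma_j+\mu'+r\le-1$, we can apply \eqref{eq:low} to the $j$th step with $\gamma=e^{-a}$ and $\eps'=\mu'a/\tau$. For large $\tau$ one has $\tau V(e^{-a})\le1$, and the claim for $j-1$ follows.
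\end{proof}

\subsection{Survival estimates for the limit scheme}

By (F4), we may take $S_i(x,y)=\cL(x,i-1;y,i)$ in \eqref{eq:qn}. Then $\sigma_j\le\cL(x_0,0;x_j,j)$. An event is called \emph{negligible} if its probability is $O(n^{-A})$ for every $A$. Points and paths subject to strict inequalities are chosen with rational coordinates, so that all choices are measurable.

By \eqref{eq:env} and scaling, outside a negligible event,
\begin{equation}\label{eq:loc}
\cL(0,0;y,j)\le n^{1/3}\log^2n-\frac{y^2}{6n}\qquad\text{for all }1\le j\le3n,\ y\in\R.
\end{equation}
In particular, if $x_0=0$ and $\sigma_j\ge-n^{1/3}\log^2n$, then $|x_j|\le4n^{2/3}\log n$.

\begin{lemma}\label{lem:apriori}
For $n\ge2$ and $r\ge1$ one has
\begin{gather}
\E[H_n(0)]\ge-Cn^{1/3},\label{eq:mean}\\
\PP\Bigl(\sup_{|x|\le r^2}H_n(x)\ge-r\Bigr)\le Cr^2n^{-2/3},\label{eq:twothirds}\\
q_n\ge cn^{-4/3}/\log^2n.\label{eq:fourthirds}
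\end{gather}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{eq:mean}.} Let $F_i=\sup_y\cL(y,n-i;0,n)$ for $1\le i\le n$. A maximizing path from $(0,0)$ to $(0,n)$ shows that
\[
H_n(0)\ge\cL(0,0;0,n)-\max_iF_i^+.
\]
Let $\lambda>0$. At the first $i$ with $F_i>\lambda$, choose $y$ with $\cL(y,n-i;0,n)>\lambda$. If $i<n$, then $\cL(y,0;y,n-i)\ge0$ with conditional probability $c>0$, and in that case $F_n>\lambda$. Thus $\PP(\max_iF_i>\lambda)\le C\PP(F_n>\lambda)$. Finally, $\E[F_n^+]\le Cn^{1/3}$ by \eqref{eq:env}.

\emph{Proof of \eqref{eq:twothirds}.} Let $p_n=\PP(\sup_{|x|\le1}H_n(x)\ge-1)$, which is nonincreasing in $n$. Define $H^n=0$ and, for $k<n$,
\begin{equation}\label{eq:rec}
G^k(x)=\sup_y\bigl[S_{k+1}(x,y)+H^{k+1}(y)\bigr],\qquad H^k=\min(G^k,0).
\end{equation}
Then $H^0=H_n$, and $H^k$ has the law of $H_{n-k}$. If $H^{k+1}(y)>-2$ for some $|y|\le1$, then $S_{k+1}(0,y)\ge4$ with conditional probability at least $c$. Therefore
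\begin{equation}\label{eq:G}
\PP(G^k(0)>2)\ge cp_n.
\end{equation}

For $1\le k\le n$, let $\psi_k=\cL(0,0;\cdot,k)$ and $Y_k=\sup(\psi_k+H^k)$. Let $X_k$ be the leftmost maximizer of $\psi_k$. The composition rule gives $Y_{k+1}=\sup(\psi_k+G^k)\ge Y_k$. Since $H^k\le0$, one also has $Y_k\le\psi_k(X_k)$. Hence
\[
Y_{k+1}-Y_k\ge G^k(X_k)^+.
\]
The field $G^k$ is stationary and independent of $X_k$, so the right-hand side has mean at least $cp_n$. Since $Y_1\ge H_n(0)$, summing over $k$ gives
\[
c(n-1)p_n\le\E[\sup\psi_n]-\E[H_n(0)]\le Cn^{1/3}.
\]
This is the case $r=1$. In general, keep only the sums whose index is a multiple of $\lceil r^3\rceil$. By scaling,
\begin{equation}\label{eq:coarse}
\PP\Bigl(\sup_{|x|\le r^2}H_n(x)\ge-r\Bigr)\le p_{\lfloor n/\lceil r^3\rceil\rfloor},
\end{equation}
where $p_0=1$. This proves \eqref{eq:twothirds}.

\emph{Proof of \eqref{eq:fourthirds}.} We may take $n$ large. By \eqref{eq:mean}, there is $C_1$ such that, with probability at least $1/2$, some path from $(0,n)$ makes $n$ steps with all sums above $-C_1n^{1/3}$. Independently, $\cL(0,0;0,n)\ge(C_1+1)n^{1/3}$ with probability $c$. On both events, put a maximizing path from $(0,0)$ to $(0,n)$ in front of the first path. The resulting path has $\sigma_j\ge n^{1/3}$ for $n\le j\le2n$.

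Discard a negligible event. By the time reversal of \eqref{eq:loc}, one has $\sigma_j\ge-n^{1/3}\log^2n$ for $j\le n$. Hence $|x_j|\le4n^{2/3}\log n$, and \eqref{eq:env} gives $\sigma_j-\sigma_{j-1}\le2\log^2n$ for these $j$.

For each $\lambda\in(0,n^{1/3})$, consider the last $j$ with $\sigma_j\le\lambda$. This yields at least $n^{1/3}/(2\log^2n)$ distinct indices $j<n$. For each of them, the copy of $H_n$ built from $S_{j+1},\dots,S_{j+n}$ vanishes at $x_j$. On the other hand, the expected number of $j<n$ for which this copy vanishes somewhere in $\{|x|\le4n^{2/3}\log n\}$ is at most $Cn^{5/3}q_n$. Comparing the two counts proves \eqref{eq:fourthirds}.
\end{proof}

The next lemma says that a surviving path gains almost the natural height $n^{1/3}$. It will allow us to join consecutive scales.

\begin{lemma}\label{lem:escape}
Let $\eta\in(0,1/10)$, $R=n^{1/3-\eta}$ and $r=2\log^4n$. For large $n$ there is an integer $1\le k\le2n$ such that the following event has probability at least $2q_nn^{-5\eta}$. There is a path of $k$ steps in $(-n^2,n^2)$ with
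\[
x_0=0,\qquad \min_{j\le k}\sigma_j>-r,\qquad \sigma_k>R/2.
\]
\end{lemma}

\begin{proof}
We first show that the existence of a path from $0$ with $|\sigma_j|\le R$ for all $j\le n$ is negligible. By \eqref{eq:loc}, we may assume that $|x_j|\le4n^{2/3}\log n$. Cover this range by $Cn^{2\eta}\log n$ intervals of length $R^2$.

Fix an integer $J$ and let $d=\lfloor n/(2J)\rfloor$. For odd $i<2J$, follow the path for $d$ steps forwards from time $id$, and for $d$ steps backwards. In both directions all sums are at least $-2R$. Thus two \emph{independent} copies of $H_d$ are at least $-2R$ at the same point. By \eqref{eq:twothirds}, this has probability at most
\[
C_J\,n^{2\eta}\log n\cdot(n^{-2\eta})^2=C_J\,n^{-2\eta}\log n.
\]
The events for the $J$ odd values of $i$ use disjoint sets of sheets, so their probabilities multiply. Since $J$ is arbitrary, the claim follows.

Next, put an independent step in front of a path from the event in \eqref{eq:qn}. With probability $c$, the step from $0$ to $x_0$ has weight at least $-x_0^2$. Hence $\PP(H_n(0)>-r)\ge cq_n$.

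Let $j_*$ be the first $j$ for which some path from $0$ has all sums up to $j$ above $-r$ and has $\sigma_j>R$. This is a stopping time. The first part and \eqref{eq:fourthirds} give $\PP(j_*\le n)\ge cq_n$. Put $\Delta=\lceil n^{1-4\eta}\rceil$, so that $\Delta^{1/3}=o(R)$. By \eqref{eq:mean}, with conditional probability at least $1/2$, the path can be continued for $\Delta$ steps with all new sums above $R/2$. Stop it at the next multiple of $\Delta$. There are at most $2n^{4\eta}$ possible multiples, so one of them, say $k$, occurs with probability at least $cq_nn^{-4\eta}$. The restriction to $(-n^2,n^2)$ follows from \eqref{eq:loc}.
\end{proof}

\subsection{Moment asymptotics}\label{sec:moments}

For $\eps>0$ we need a lower bound which is uniform in time.

\begin{lemma}\label{lem:depth}
There are constants $A_0,C_0$ such that, for $\eps\in(0,1]$ and $s\ge A_0\eps^{-3/2}$,
\[
\PP\Bigl(\inf_{[0,1]}u(s,\cdot)\ge\exp(-C_0\eps^{-1/2})\Bigr)\ge\frac12.
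\]
\end{lemma}

\begin{proof}
Write $s=k\tau$ with $k$ an integer and $\tau\eps^{3/2}\in[A_0,2A_0]$. Set $a=a_\tau$ and $\mu=\eps\tau/a\in[A_0^{2/3},2A_0^{2/3}]$. Define
\begin{gather*}
\ell_j=a^{-1}\log\inf_{[0,1]}u(j\tau,\cdot),\qquad
\xi_j=a^{-1}\log\inf_{x,y\in[0,1]}Z((j-1)\tau,y;j\tau,x),\\
\zeta_j=a^{-1}\log^+\sup_{0<v\le\tau}\|L_{(j-1)\tau,(j-1)\tau+v}\one_{[0,1]}\|_\infty.
\end{gather*}
For large $A_0$, inequality \eqref{eq:low} with $\gamma=e^{-a}$ gives
\[
\ell_j\ge\min(\ell_{j-1},-1-\mu-\zeta_j)+\mu+\xi_j-1.
\]
The variables $X_j=1+|\xi_j|+\zeta_j$ are independent and identically distributed. By \eqref{eq:env} and \eqref{eq:max}, their mean is bounded uniformly in $\tau$. Since $\ell_0=0$, iteration yields
\[
\ell_k\ge-1-\mu+\min_{1\le j\le k}\sum_{i=j}^k(\mu-X_i).
\]
By the maximal ergodic inequality, the minimum is negative with probability at most $\E[X_1]/\mu$. This is at most $1/2$ for large $A_0$. Finally, $(1+\mu)a\le C_0\eps^{-1/2}$.
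\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}, with $\theta\ge2/3$ in place of $\theta>2/3$]
We take $x=0$. Fix $\eta\in(0,1/10)$ and then a large $n$, and let $T\to\infty$.

\medskip
\emph{Step 1: lower bound.} Let $k,r,R$ be as in Lemma~\ref{lem:escape}, and put $\pi=q_nn^{-5\eta}$. The event in that lemma is open for locally uniform convergence of the sheets. Apply (F3), and then Lemma~\ref{lem:lower} with $k$ steps, $A=n^2$, $\mu'=0$ and $\ell=-3r$. The exceptional probability $Ckn^2e^{-cr}$ is $o(\pi)$ by \eqref{eq:fourthirds}.

We obtain $\tau_*$ with the following property. Let $\tau\ge\tau_*$, $s\ge k\tau$ and $z\in\Z$. There are an event of probability at least $\pi$ and a random integer $z'$, both determined by the noise in $[s-k\tau,s]$, such that $|z'-z|\le(n^2+1)b_\tau$ and, on this event,
\begin{equation}\label{eq:block}
u(s-k\tau,\cdot)\ge e^{-Ra_\tau/2}\text{ on }[z',z'+1]\quad\Longrightarrow\quad u(s,\cdot)\ge e^{-3ra_\tau}\text{ on }[z,z+1].
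\end{equation}

Let $\varrho=(R/(6r))^3$ and $\tau_j=\varrho^j\tau_0$, so that $Ra_{\tau_j}/2=3ra_{\tau_{j+1}}$. Going backwards from time $t$, use consecutive time intervals of lengths $k\tau_0,\dots,k\tau_{J-1}$. Start with $z_0=0$, and let $z_{j+1}$ be the integer that the $j$th interval associates with $z_j$. Since $z_j$ is independent of the noise in that interval, all $J$ events occur with probability at least $\pi^J$. In that case, with $D=k\sum_{j<J}\tau_j$,
\begin{equation}\label{eq:chain}
u(t-D,\cdot)\ge e^{-3ra_{\tau_J}}\text{ on }[z_J,z_J+1]\quad\Longrightarrow\quad u(t,\cdot)\ge e^{-3ra_{\tau_0}}\text{ on }[z_0,z_0+1].
\end{equation}
Every $D\ge k\tau_*$ can be obtained with $\tau_0\in[\tau_*,(\varrho+1)\tau_*]$ and $J\le1+\log D/\log\varrho$. Moreover, $3ra_{\tau_J}\ge c_nD^{1/3}$.

Choose $A_1\ge1$ with $c_nA_1^{1/3}\ge C_0$. If $\eps=0$ or $t\le(A_0+A_1)\eps^{-3/2}$, take $D=t$. The premise of \eqref{eq:chain} then holds because $u(0,\cdot)=1$. Otherwise take $D=A_1\eps^{-3/2}$. The field $u(t-D,\cdot)$ is stationary and independent of the later noise. By Lemma~\ref{lem:depth}, the premise then holds with conditional probability at least $1/2$.

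In both cases $T\le D\le C_nT$ and $\E[u(t,0)^m]\ge c_{n,m}\pi^J$. Since $\log\varrho\sim(1-3\eta)\log n$, we conclude that
\begin{equation}\label{eq:liminf}
\liminf_{T\to\infty}\frac{\log\E[u(t,0)^m]}{\log T}\ge\frac1{1-3\eta}\Bigl(\frac{\log q_n}{\log n}-5\eta\Bigr)-o_n(1),
\end{equation}
where $o_n(1)\to0$ as $n\to\infty$.

\medskip
\emph{Step 2: good scales for the upper bound.} We now set $\tau_i=(n+1)^i$, $a_i=a_{\tau_i}$ and $b_i=b_{\tau_i}$. We use the indices $i$ with $2\log^6T\le\tau_i\le T/n^3$. Their number $K$ satisfies $K\sim\log T/\log(n+1)$. For each of them,
\[
a_i\ge\log^2T,\qquad \eps\tau_{i+1}\le a_i,\qquad \tau_{i+1}\le t.
\]
Let $\Gamma_i$ be the least nonnegative number such that
\[
Z(t-\tau_i,y;t,0)\le\exp\bigl(a_i\Gamma_i-y^2/(4\tau_i)\bigr)\qquad\text{for all }y.
\]
Let $S$ be the sheet of the interval $[t-\tau_{i+1},t-\tau_i]$, with scales $a'=a_{n\tau_i}$, $b'=b_{n\tau_i}$ and envelope constant $M$. By the Chapman--Kolmogorov identity,
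\[
a_{i+1}\Gamma_{i+1}\le a_i\Gamma_i+\sup_z\log^+\int_\R e^{a'[S(y,z)-ny^2/2+z^2/2]}\,b'\,{\rm d}y\le a_i\Gamma_i+a'(M+C).
\]
Here we used \eqref{eq:env} and the fact that $(y-z)^2+3y^2/2-z^2/2$ is positive definite.

For $n\ge7$ this gives $\Gamma_{i+1}\le\Gamma_i/2+M+C$. The first $\Gamma_i$ is bounded directly by \eqref{eq:env}. Thus $\sum_i\Gamma_i$ is at most twice a sum of $K$ independent variables with tails $Ce^{-r}$, where $C$ does not depend on $n$.

Call $i$ \emph{good} if $\Gamma_i\le\frac12\log^2n$. By the exponential Markov inequality, the probability that more than $\eta K$ indices are not good is at most
\[
C^Ke^{-\eta K(\log^2n)/8}\le T^{-10},
\]
provided $n$ is large.

\medskip
\emph{Step 3: upper bound.} By \eqref{eq:moment}, outside an event of probability $T^{-10}$, one has $u(s,y)\le T(1+|y|)$ for all $y$ and all the times $s=t-j\tau_i$ with $1\le j\le n+1$. Assume this, and assume that $u(t,0)\ge T^{-10/m}$.

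For a good $i$, inequality \eqref{eq:up} gives
\[
T^{-10/m}\le e^{a_i}\int_\R e^{a_i(\Gamma_i-x^2/2)}\,u(t-\tau_i,b_ix)\,b_i\,{\rm d}x.
\]
Hence, for large $T$, there is $x_0$ with
\[
a_i^{-1}\log u(t-\tau_i,b_ix_0)-x_0^2/4\ge-\tfrac12\log^2n-2.
\]
Apply Lemma~\ref{lem:upper} with final time $t-\tau_i$ and step $\tau_i$. It shows that the following event $\mathcal B_i$ occurs: some path satisfies
\[
\min_{0\le j\le n}\sigma_j^{\tau_i}-x_0^2/4+\kappa_{\tau_i}(1+|\bx|)\ge-\tfrac12\log^2n-3.
\]
This event depends only on the noise in $[t-\tau_{i+1},t-\tau_i]$. The events $\mathcal B_i$ are therefore independent.

By \eqref{eq:tight}, such paths lie in a fixed compact set, up to an event of arbitrarily small probability. The maximum of $\min_j\sigma_j-x_0^2/4$ over a compact set is a continuous function of the sheets. If it is at least $-\frac12\log^2n-4$, then the event in \eqref{eq:qn} occurs. By (F3), it follows that $\PP(\mathcal B_i)\le2q_n$ for all $i$ when $T$ is large.

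Summing over the possible sets of good indices gives
\[
\PP\bigl(u(t,0)\ge T^{-10/m}\bigr)\le2T^{-10}+2^K(2q_n)^{(1-\eta)K}.
\]
By H\"older's inequality and \eqref{eq:moment}, $\E[u(t,0)^m]$ is at most $T^{-10}$ plus a constant times the power $1-\eta$ of this probability. Using \eqref{eq:fourthirds}, we obtain
\begin{equation}\label{eq:limsup}
\limsup_{T\to\infty}\frac{\log\E[u(t,0)^m]}{\log T}\le(1-\eta)^2\,\frac{\log q_n}{\log n}+o_n(1).
\end{equation}

\medskip
\emph{Step 4: conclusion.} Let $\theta_-\le\theta_+$ be the lower and upper limits of $-\log q_n/\log n$. By Lemma~\ref{lem:apriori}, both lie in $[2/3,4/3]$. Let $n\to\infty$ along suitable subsequences, and then let $\eta\to0$. The left-hand side of \eqref{eq:liminf} is at least $-\theta_-$, and that of \eqref{eq:limsup} is at most $-\theta_+$. Hence $\theta_-=\theta_+$, and \eqref{eq:main} holds.
\end{proof}

\subsection{Proof of the strict inequality}\label{sec:strict}

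The proof of \eqref{eq:twothirds} used only that $H^k\le0$. We improve it by showing that $H^k$ is well below $0$ on intervals of many different scales.

\begin{proof}[Proof that $\theta>2/3$]
\emph{Step 1: holes.} We claim that there are constants $K,A,c$ such that the following holds with probability at least $1-n^{-5}$, for large $n$. For at least $c\log n$ indices $j\ge1$ with $K^{3j}\le n$, there are points $y_j\in[K^{2j},AK^{2j}]$ such that
\begin{equation}\label{eq:hole}
H_n\le-K^j/2\quad\text{on }[y_j-K^{2j-2},y_j+K^{2j-2}],
\end{equation}
and these intervals are disjoint. We call their interiors \emph{holes}.

Let $K$ be a large integer and $t_j=\sum_{0\le i<j}K^{3i}$. Consider the time blocks $[t_j,t_{j+1}]$ for $0\le j\le J$, where $J$ is maximal with $t_{J+1}\le n$. The processes
\[
\mathcal A_j(w)=K^{-j}\sup_z\cL(K^{2j}w,t_j;z,t_{j+1})
\]
are independent copies of the first process in (F5). They are continuous and grow at most logarithmically. Hence, for some $K_0$, the event $\sup_w[\mathcal A_j(w)-K_0w^2]<-1$ has positive probability. By ergodicity there is $A=A(K)$ such that, with probability at least $1-K^{-100}$, some $y\in[1,A]$ satisfies
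\begin{equation}\label{eq:airy}
\mathcal A_j(w)\le-1+K_0(w-y)^2\qquad\text{for all }w.
\end{equation}
Put $y_j=K^{2j}y$, with $y=1$ if there is no such point. For $i<j$, let $M_{ij}$ be the envelope constant of the rescaled sheet of block $i$, centred at $y_j$. Set $X_j=\sum_{i<j}K^{i-j+1}M_{ij}$.

Consider a path which starts in the interval of \eqref{eq:hole}. Let $DK^{2j-2}$ be its largest distance from $y_j$ at the times $t_0,\dots,t_j$. By \eqref{eq:env}, the Cauchy--Schwarz inequality and $t_j\le2K^{3j-3}$,
\begin{align*}
\sigma_{t_j}&\le\sum_{i<j}K^i\bigl[M_{ij}+\log\bigl(2+2DK^{2(j-1-i)}\bigr)\bigr]-\tfrac12K^{j-1}\bigl((D-1)^+\bigr)^2\\
&\le K^{j-1}\bigl(X_j+C-D^2/4\bigr),
\end{align*}
with $C$ independent of $K$. If \eqref{eq:airy} holds, block $j$ adds at most $-K^j+K^{j-4}K_0D^2$. Therefore, for large $K$, the bound \eqref{eq:hole} follows from \eqref{eq:airy} and $X_j\le K/4$.

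Given the blocks after block $i$, each $M_{ij}$ has the law of $M$. By convexity, the conditional mean of $\exp(\frac14\sum_{j>i}K^{i-j+1}M_{ij})$ is at most $C$. Integrating out the blocks in increasing order gives $\E\exp(\frac14\sum_jX_j)\le C^J$. Thus \eqref{eq:hole} holds for at least $J/2$ indices, except with probability
\[
C^Je^{-KJ/64}+2^JK^{-25J}\le n^{-5}.
\]
Keeping one residue class modulo a large constant makes the intervals disjoint. The claim follows. From now on, constants may depend on $K$ and $A$.

\medskip
\emph{Step 2: a Brownian estimate.} Fix such a family of holes, and let $\Lambda=n^{2/3}\log^2n$. Let $X$ be a Brownian motion of variance $2$ started from $0$. For $y\ge1$ outside the holes, let $\mathcal S_y$ be the event that, up to time $y$,
\[
X\ge-1\text{ on }[0,1],\qquad X>-K^j/2\text{ on hole }j,\qquad X>0\text{ elsewhere in }[1,y].
\]
We claim that, for some $c_1>0$,
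\begin{equation}\label{eq:gain}
\PP(\mathcal S_{3\Lambda})\ge cn^{c_1}\Lambda^{-1/2}.
\end{equation}

Put $w(y)=\E[X(y);\mathcal S_y]$ and $v(y)=\E[X(y)^3;\mathcal S_y]$. Between holes, $w$ is constant and $v'=6w$. Consider a hole of length $d$. Its depth $K^j/2$ is a fixed multiple of $\sqrt d$. Suppose that $X$ enters it at height $x>0$.
\begin{itemize}
\item The trajectories which stay positive contribute $x$ to $w$ and $x^3+6dx$ to $v$.
\item The other admissible trajectories contribute at most $Cd^{3/2}$ to $v$. If $x\le C'\sqrt d$, they contribute at least $c(C')\sqrt d$ to $w$.
\end{itemize}
In particular, the total contribution to $w$ is at least $c\sqrt d$ for every $x>0$. So $w$ is nondecreasing, and across a hole $v$ grows by at most $Cd$ times the new value of $w$. It follows that $v(y)\le Cyw(y)$.

At the left end of a hole one has $y\le Cd$. By Markov's inequality, at least half of $w(y)$ then comes from $\{X(y)\le C'\sqrt d\}$, for a suitable $C'$. Each hole therefore multiplies $w$ by at least $1+c$, and $w(3\Lambda)\ge cn^{c_1}$. H\"older's inequality gives $\PP(\mathcal S_y)\ge w(y)^{3/2}v(y)^{-1/2}$, and \eqref{eq:gain} follows. Without holes, the same bound holds with $c_1=0$.

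\medskip
\emph{Step 3: the telescoping sum.} Run the recursion \eqref{eq:rec} from time $3n$, with terminal value $0$ on $[-\Lambda,\Lambda]$ and $-\infty$ elsewhere. Call the resulting fields $\hat G^k$ and $\hat H^k$. With $B$ as in (F5), let
\[
\psi_k(x)=\sup_y[B(y)+\cL(y,0;x,k)],\qquad Y_k=\sup(\psi_k+\hat H^k).
\]
As before, $Y_{k+1}=\sup(\psi_k+\hat G^k)\ge Y_k$. The path used for \eqref{eq:mean} ends at $0$, so $\E[Y_1]\ge-Cn^{1/3}$. By scaling and (F5), $\E[Y_{3n}]\le Cn^{1/3}+C\sqrt\Lambda$. Hence there is $k\in[n,2n]$ with
\begin{equation}\label{eq:increment}
\E[Y_{k+1}-Y_k]\le Cn^{-2/3}\log n.
\end{equation}

For an integer $x$ with $|x|\le n^{2/3}$, let $\mathcal E_x$ be the event that $\hat G^k(x)>2$ and
\[
\psi_k(y)\le\psi_k(x)+1\ \text{ for }|y-x|\le1,\qquad
\psi_k(y)+\hat H^k(y)<\psi_k(x)\ \text{ for }|y-x|\ge1.
\]
Since $\hat H^k(x)=0$ on $\mathcal E_x$, these events are disjoint. On each of them, $Y_{k+1}-Y_k\ge1$.

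Applying \eqref{eq:coarse} with $N=\lceil n\log^7n\rceil$ steps and $r=\log^2N$ gives $p_{3n}\ge q_N=n^{-\theta-o(1)}$. By \eqref{eq:G} and \eqref{eq:loc}, it follows that $\PP(\hat G^k(x)>2)\ge n^{-\theta-o(1)}$. This bound persists if we require two further properties.
\begin{itemize}
\item The function $\hat H^k(x+\cdot)$ has holes as in Step 1. This fails with probability at most $n^{-5}$, since $\hat H^k$ lies below a copy of $H_n$.
\item One has $\hat H^k(y)\le-y^2/(10n)$ for $|y|\ge2\Lambda$. By \eqref{eq:env}, this fails only on a negligible event.
\end{itemize}

Condition on such a realization of $\hat G^k$. The processes $\psi_k(x)-\psi_k(x\pm\cdot)$ are independent Brownian motions. Use Step 2 up to distance $3\Lambda$, with the holes on the right and without holes on the left. Beyond that distance, the parabolic bound gives the required inequality with probability at least $c$. Thus $\PP(\mathcal E_x)\ge n^{-\theta+c_1-o(1)}\Lambda^{-1}$.

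Summing over $x$ gives $\E[Y_{k+1}-Y_k]\ge n^{-\theta+c_1-o(1)}$. With \eqref{eq:increment}, this yields $\theta\ge2/3+c_1$. Theorem~\ref{theo:main} is now fully proved.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:limit}}

\begin{proof}
Along any sequence $N\to\infty$, Skorokhod's theorem lets us couple copies of the noise so that the convergence in (F3) is almost sure. It then suffices to prove convergence in probability of $g_N=a_N^{-1}\log u(Nt,b_Nx)$ for each fixed $(t,x)$.

Let $n$ be a large power of $2$, $\delta=t/n$ and $\tau=N\delta$. Then $a_\tau=\delta^{1/3}a_N$ and $\eps\tau/a_\tau=\mu\delta^{2/3}\le1$. The sheets $S_i^\tau$ converge to those of Proposition~\ref{propo:path}.

By \eqref{eq:moment}, the hypothesis of Lemma~\ref{lem:upper} holds with probability tending to one. On the event $g_N\ge\mathcal H^{\mu,n}(t,x)$, the path given by that lemma is tight by \eqref{eq:tight}. Hence $(g_N-\mathcal H^{\mu,n}(t,x))^+\to0$ in probability.

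Conversely, by \eqref{eq:mean} and \eqref{eq:loc}, the supremum in \eqref{eq:path} may be restricted to paths in $[-n^2,n^2]$, with probability $1-o_n(1)$. Apply Lemma~\ref{lem:lower} with $A=n^2$, $r=\log^2n$ and $\mu'=\mu\delta^{2/3}$. Its premise holds because $u(0,\cdot)=1$. We obtain
\[
\liminf_{N\to\infty}\PP\bigl(g_N\ge\mathcal H^{\mu,n}(t,x)-3\delta^{1/3}\log^2n\bigr)\ge1-o_n(1).
\]
Letting $n\to\infty$ proves the convergence.

By \eqref{eq:mean}, $\E[\mathcal H^\mu(t,x)]\ge-Ct^{1/3}$, so the limit is finite. To see that it is negative, let $s=2^{-i}t$ and keep only the first $n'=2^{-i}n$ steps in \eqref{eq:path}. If $\mathcal H^\mu(t,x)=0$, then a copy of $H_{n'}(0)$ is at least $-(\mu+1)s^{2/3}(n')^{1/3}$. By \eqref{eq:twothirds}, this has probability at most $Cs^{4/3}$ for large $n$. Since $s$ is arbitrarily small, the proof is complete.
\end{proof}

\section{Generalization to localized initial values}\label{sec:local}

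The same arguments give the spreading exponent. It is negative, since $\theta>2/3$.

\begin{theorem}\label{theo:local}
Let $V$ satisfy Assumption~\ref{ass:V} and let $\eps=0$. Replace the initial value in \eqref{eq:spde} by a continuous, compactly supported function $u_0\ge0$ which is positive on $[0,1]$. Then, for every $m>0$,
\[
\E\int_\R u(t,x)^m\,{\rm d}x=t^{2/3-\theta+o(1)}\qquad\text{as }t\to\infty.
\]
\end{theorem}

\begin{proof}
Let $K=\max(1,\|u_0\|_\infty)$. The field $u/K$ solves the equation with saturation $V(K\,\cdot)\ge V$, so it lies below the solution started from $1$. By Theorem~\ref{theo:main}, the region $|x|\le b_t\log t$ contributes at most $t^{2/3-\theta+o(1)}$.

Let $|y|\ge\log t$. By \eqref{eq:up} and \eqref{eq:env}, one has $u(t,b_ty)\le Ce^{-y^2/2}$ except with probability $Ce^{-y^2/4}$. With \eqref{eq:moment} and the Cauchy--Schwarz inequality, this gives $\E[u(t,b_ty)^m]\le Ce^{-cy^2}$. The upper bound follows.

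For the lower bound we use the notation of Step 1 in Section~\ref{sec:moments}. Start the chain \eqref{eq:chain} from any integer $z_0$ with $|z_0|\le b_{\tau_J}$. Then $|z_J|\le n^3\lfloor b_{\tau_J}\rfloor$. Before the chain, insert $n^3$ steps of length $\tau=\tau_J$, and choose $J$ and $\tau_0\in[\tau_*,(\varrho+1)\tau_*]$ so that $t=D+n^3\tau$.

An Airy sheet exceeds $1$ at any given point $(0,y)$, $|y|\le1$, with probability at least an absolute constant. Apply (F3) and Lemma~\ref{lem:lower} with one step, $A=1$ and $\ell=-3r$. With probability at least $c$, one step carries the bound $u\ge e^{-3ra_\tau}$ from $[z',z'+1]$ to any prescribed $[z,z+1]$ with $|z-z'|\le b_\tau$.

For large $t$, this bound holds on $[0,1]$ at time $0$. The integer $z_J$ is independent of the inserted steps. Hence the premise of \eqref{eq:chain} holds with conditional probability at least $c^{n^3}$. There are at least $c_nt^{2/3}$ choices of $z_0$, so
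\[
\E\int_\R u(t,x)^m\,{\rm d}x\ge c_{n,m}\,t^{2/3}\pi^J.
\]
We conclude as in \eqref{eq:liminf}, letting $n\to\infty$ and then $\eta\to0$.
\end{proof}

\appendix
\section{Proof of the auxiliary inequalities}\label{sec:app}

\begin{proof}[Proof of \eqref{eq:moment}]
Let $m\ge2$ and $\kappa>0$. Since $V$ tends to infinity, the drift is at most $C_\kappa-\kappa u$. Let $g_t$ be the heat kernel. The mild formulation with damping $\kappa$ gives
\[
0\le u(t,x)\le1+\frac{C_\kappa}\kappa+\int_0^t\!\!\int_\R e^{-\kappa(t-s)}g_{t-s}(x-y)u(s,y)\,W({\rm d}s,{\rm d}y).
\]
By the Burkholder--Davis--Gundy inequality, the $L^m(\Omega)$ norm of the integral is at most $C_m\kappa^{-1/4}\sup_{s\le t}\|u(s,0)\|_{L^m(\Omega)}$. This supremum is finite by \eqref{eq:up}. For large $\kappa$ it can be absorbed, which bounds all moments uniformly in $t$ and $\eps$.

The drift then also has bounded moments. Kolmogorov's criterion, applied to the mild formulation on $[(t-1)^+,t]$, gives the supremum in space.
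\end{proof}

\begin{proof}[Proof of \eqref{eq:env}]
For $x,y\in[0,1]$, the inequality in (F1) gives
\[
S^\tau(x,0)+S^\tau(0,y)-S^\tau(0,0)\le S^\tau(x,y)\le S^\tau(x,1)+S^\tau(0,y)-S^\tau(0,1).
\]
By (F1) and (F2), the supremum of $|S^\tau(x,y)+(x-y)^2|$ over any unit square therefore exceeds $r$ with probability at most $Ce^{-4r}$. By (F3), this also holds for $\tau=\infty$. A union bound over the squares of $\Z^2$ completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:max}]
Let $a=a_\tau$, $w_s=L_{0,s}\one_{[-2b_\tau,2b_\tau]}$ and $\mathfrak m_s=\int w_s$. We may assume $r\ge1$. By \eqref{eq:env}, $\log\mathfrak m_{2\tau}\le Ca(1+M)$.

For an integer $0\le j\le\tau$, one has $\mathfrak m_{2\tau}=\int w_j\phi_j$, where $\phi_j(y)=\int Z(j,y;2\tau,x)\,{\rm d}x$ is independent of $\mathcal F_j$. By \eqref{eq:env}, each $\phi_j(y)$ is at least $e^{-Ca}$ with probability at least $3/4$. Markov's inequality then gives
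\[
\PP\bigl(\mathfrak m_{2\tau}\ge\tfrac12e^{-Ca}\mathfrak m_j\mid\mathcal F_j\bigr)\ge\tfrac12.
\]
Apply this at the first $j$ with $\mathfrak m_j>e^{ra/2}$, as in Ottaviani's inequality. We get
\[
\PP\Bigl(\max_{j\le\tau}\mathfrak m_j>e^{ra/2}\Bigr)\le Ce^{-cr}.
\]

The standard moment and increment bounds for the linear equation on a bounded time interval have Gaussian decay in space, see \cite{AJRS}. With Kolmogorov's criterion on unit boxes, they show that $\sup_{1\le s\le2}\|Z(0,0;s,\cdot)\|_\infty$ and $\sup_{s\le1}\|L_{0,s}\one_{[0,1]}\|_\infty$ are integrable. By linearity,
\[
\E\Bigl[\sup_{j+1\le s\le j+2}\|w_s\|_\infty\Bigm|\mathcal F_j\Bigr]\le C\mathfrak m_j,\qquad
\E\Bigl[\sup_{s\le1}\|w_s\|_\infty\Bigr]\le Cb_\tau.
\]
The probability in \eqref{eq:max} is thus at most $Ce^{-cr}+C\tau e^{-ra/2}\le Ce^{-cr}$.
\end{proof}

\end{document}
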